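\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\h}{\hbar}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\g}{\gamma}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\calt}{\mathcal T}
\newcommand{\calo}{\mathcal O}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\title{A mirror theorem for complete intersections in varieties of Fano type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the quantum differential equation of any non-singular complete intersection in a variety of Fano type is solved, after a mirror transformation, by series which satisfy a linear PDE system of finite rank with polynomial coefficients. No group action is assumed, and neither the defining divisors nor the first Chern class have to be non-negative.
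\end{abstract}

{\bf 0. Introduction.}
Let $X$ be a normal $\QQ$-factorial complex projective variety of {\em Fano type}: for some effective $\QQ$-divisor $\Delta$ the pair $(X,\Delta)$ is Kawamata log terminal (klt) and $-(K_X+\Delta)$ is ample. Toric varieties, spherical varieties and weak Fano manifolds are of Fano type. The property is preserved by flips, by contractions and by reductive GIT quotients \cite{BGLM}.

Take arbitrary prime divisors $V_1,\dots,V_l$ in $X$, $l\ge0$, and a connected component $Y$ of their intersection. We require only that, {\em along $Y$}, the variety $X$ is non-singular and the $V_a$ are non-singular and transverse. For $l=0$ we have $Y=X$.

Degrees of curves in $Y$ will be measured in the lattice $N_1(X)$ of numerical classes. Denote by $\La$ the semigroup of effective classes, by $q^d=q_1^{d_1}\cdots q_k^{d_k}$ the monomial of a class $d$, and by $p_1,\dots,p_k$ the rational divisor classes with $p_i\cdot d=d_i$. Throughout, $H^*$ means even cohomology over $\QQ$, graded by half the usual degree. We put
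\[ \deg\h=1,\qquad \deg q^d=(-K_X-V_1-\dots-V_l)\cdot d . \]
The quantum differential equation of $Y$ at $\tau\in H^*(Y)$ has the fundamental solution $S_\tau$, defined through genus $0$ Gromov--Witten invariants by
\[ (S_\tau a,b)=(a,b)+\sum_{d,n}\frac{q^d}{n!}
\Big\lan a,\tau,\dots,\tau,\frac{b}{\h-\psi}\Big\ran_{0,n+2,d}. \tag{0.1} \]
The vector $S_\tau1$ is the $J$-function of $Y$.

Put $\nabla_i=\h q_i\,\p/\p q_i+p_i$. We call a series $f\in H^*(Y)[\h^{\pm1}][[\La]]$ {\em holonomic} if the series $\nabla_1^{c_1}\cdots\nabla_k^{c_k}f$ span a finite-dimensional space over the field of rational functions $\QQ(q,\h)$. Equivalently, $e^{p\log q/\h}f$ satisfies a linear PDE system of finite rank with polynomial coefficients.

\medskip

{\bf Theorem 0.1.} {\em Let $Y$ be a non-singular complete intersection in a variety of Fano type, as above. There exist a mirror map and a gauge transformation
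\[ \tau(q)\in H^*(Y)[[\La]],\qquad G(q,\h)\in\operatorname{End}(H^*(Y))[\h][[\La]], \]
homogeneous of degrees $1$ and $0$, with $\tau(0)=0$ and $G(0,\h)=1$, such that all columns of the matrix $S_{\tau(q)}G(q,\h)$ are holonomic.}

\medskip

Denote by $I$ the holonomic series $S_{\tau(q)}G(q,\h)1$.

\medskip

{\bf Corollary 0.2.} {\em Suppose that $-K_X-\sum V_a$ is nef and that the $p_i$ span $H^2(Y)$. Then $e^{(t_0+p\log q)/\h}I$ is obtained from the small $J$-function $e^{(t_0+p\log q)/\h}S_01$ by a homogeneous substitution
\[ t_0\mapsto t_0+f_0(q)\h+h(q),\qquad \log q_i\mapsto\log q_i+f_i(q), \]
where $f_0,f_i,h$ have no constant terms. In particular, this applies in the Calabi--Yau case $\sum V_a=-K_X$, whether or not $-K_X$ is nef.}

\medskip

{\bf Corollary 0.3.} {\em For any $Y$ as in Theorem 0.1, the elements $p_i+q_i\,\p\tau/\p q_i$ of the quantum cohomology algebra at $\tau(q)$ are algebraic over $\QQ(q)$.}

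\medskip

{\em Remarks.} 1) Givental \cite{G2} proved Corollary 0.2 for toric manifolds $X$ and nef $V_a$, with an explicit hypergeometric series $I$. His generalized mirror conjecture \cite{G1,G2} predicts that, up to a change of variables, the quantum $\mathcal D$-module of a K\"ahler manifold comes from oscillating integrals over an algebraic family. Such integrals are holonomic. For a Fano manifold holonomicity is automatic, since the quantum product is polynomial in $q$. In the presence of curves with $c_1\cdot d\le0$ the quantum product is only a formal power series, and holonomicity becomes a strong constraint on the invariants.

2) Holonomic $I$-functions are known for toric varieties and stacks without positivity \cite{I1,CCIT}, for GIT quotients of vector spaces \cite{CK,We}, and for complete intersections in them, including non-convex ones \cite{Wa,Gu,We}. These results rest on a presentation of the target as a quotient. The theorems of \cite{CG,Br,IK} carry a given $I$-function to convex complete intersections and to bundles. Theorem 0.1 starts from neither a presentation nor an $I$-function. Its hypothesis is a condition from birational geometry.

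3) Theorem 0.1 is an existence theorem. It gives no closed formula for $I$, and we do not construct the oscillating integrals. As already happens for toric varieties, the PDE system can have more solutions than $I$ has components.

\medskip

We deduce Theorem 0.1 from a result which holds for every projective manifold $Z$ with a simple normal crossing divisor $D_1+\dots+D_r$. For $A\subset\{1,\dots,r\}$ write $D_A=\bigcap_{i\in A}D_i$, so that $D_\emptyset=Z$. Given $\g\in H^*(D_A)$ and another subset $J$, let $\g_J\in H^*(D_J)$ be the result of restricting $\g$ to $D_{A\cup J}$ and pushing forward to $D_J$. For $m\in\ZZ^r$ put $\nu(m)=\{i\mid m_i<0\}$, and for $\g\in H^*(D_{\nu(m)})$ put
\[ \Phi_J(m,\g)=\g_J\ \prod_{i\notin J}\ \prod_{0<c<-m_i}(D_i-c\h)\ \ \prod_{j\in J}\ \prod_{0<c\le m_j}(D_j+c\h). \]
A curve class $d$ in $Z$ determines the vector $Dd=(D_1\cdot d,\dots,D_r\cdot d)$. By an {\em $I$-function} of a manifold we mean a series $S_\tau u$, where $u$ has coefficients polynomial in $\h$, and $\tau=0$, $u=1$ at $q=0$.

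\medskip

{\bf Theorem 0.4.} {\em There exist classes $\g_d\in H^*(D_{\nu(Dd)})[\h^{\pm1}]$, indexed by the effective curve classes of $Z$ and with $\g_0=1$, such that for every $J$ the series
\[ I_J=\sum_d q^d\,\Phi_J(Dd,\g_d) \]
is a homogeneous $I$-function of the stratum $D_J$.}

\medskip

{\bf Example: the toric case.} Let $Z$ be toric, with toric divisors $u_1,\dots,u_N$, and let $D$ consist of the $u_i$ and of generic nef divisors $V_a$. Substitute $\g_d=\prod_i\prod_{0<c\le u_i\cdot d}(u_i+c\h)^{-1}$, and let $J$ index the $V_a$. Then $I_J$ is the series $(*)$ of \cite{G2} without its exponential prefactor. Thus Theorem 0.4 says that the {\em numerators} of that series have a counterpart for any pair $(Z,D)$. $\square$

\medskip

These numerators force a term $q^d$ with $D_i\cdot d\ll0$ to have high degree. The klt condition says that this gain outweighs the possible negativity of $c_1\cdot d$. As a result only finitely many leading terms of each degree can occur, and differential equations exist by a count of dimensions.

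Theorem 0.4 is proved in Sections 2--5, by means of shift operators on the deformation of $Z$ to the normal cones of the $D_i$. The dimension count occupies Section 6. In Section 7 we move the singularities of $\Delta$ away from $Y$ and finish the proof.

Several of the ideas have earlier sources. The deformation to the normal cone serves as a master space in \cite{FL2,I3}. Iritani \cite{I2} recovered the toric mirror map from flows generated by shift operators. For nef $D_i$, hypergeometric series attached to the pair $(Z,D)$ appear in \cite{TY}. In symplectic cohomology, a condition on boundary coefficients similar to ours is used in \cite{BSV}, and a similar action of the Weyl algebra in \cite{PS}. Proving holonomicity by counting dimensions is a method of Bernstein and Lipshitz (see \cite{Li}).

\medskip

{\bf 1. Facts from Gromov--Witten theory.}
Let $W$ be a non-singular variety with an action of $T=(\CC^*)^r$ and an equivariant projective morphism $(t_1,\dots,t_r):W\to\CC^r$, where $T$ scales the coordinates of $\CC^r$. The case $r=0$ is that of a projective manifold. The cohomology $H=H^*_T(W)$ is free over $\QQ[\la_1,\dots,\la_r]$, where $\la_i$ is the class of the divisor $t_i=0$. Evaluation maps are proper, so the quantum product $\circ$ is defined on $H$ without localization. The operator $S_\tau$ is defined by (0.1) and has coefficients rational in $\la,\h$. We use four known facts.

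(1) (See \cite{G3}, \cite[\S2]{I3}.) For a divisor class $p$, let $\p_p$ multiply the Novikov monomial of a curve class by its degree against $p$, and put $\nabla_p=\h\p_p+p$. The derivative of $S_\tau$ in the direction $a\in H$ is $\h^{-1}S_\tau(a\,\circ)$. If $\tau$ and $u$ depend on the Novikov variables, then
\[ \nabla_p(S_\tau u)=S_\tau\big(\h\p_pu+(p+\p_p\tau)\circ u\big). \tag{1.1} \]

(2) (See \cite{CG,G3}.) A series $f$ is an $I$-function if and only if $\h f$ lies on the Lagrangian cone, that is,
\[ \h f=\h+\mathbf t(\h)+\sum_{d,n,\alpha}\frac{q^d}{n!}\,\phi^\alpha
\Big\lan\frac{\phi_\alpha}{\h-\psi},\mathbf t(-\psi),\dots,\mathbf t(-\psi)\Big\ran_{0,n+1,d} \tag{1.2} \]
for some $\mathbf t(\h)$ which has no negative powers of $\h$ and vanishes at $q=0$. Here $\phi_\alpha,\phi^\alpha$ are dual bases, and additional formal parameters are allowed. The series $f=S_\tau u$ determines $\tau$ and $u$. The map $a\mapsto a\circ u|_{\h=0}$ is bijective. So (1) implies, for $\epsilon^2=0$:
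\[ f+\epsilon g/\h\ \text{ is an $I$-function}\iff S_\tau^{-1}g\ \text{ has coefficients in }H[\h]. \tag{1.3} \]

(3) (See \cite{Br,FL1}, \cite[\S4]{I3}.) Restrict an $I$-function of $W$ to a component $F$ of the fixed locus and expand it at $\h=0$. The result satisfies (1.2) for the theory of $F$ twisted by the inverse equivariant Euler class of the normal bundle.

(4) (See \cite[\S3]{I2}, and also \cite{BMO}.) Identify localized cohomology with the cohomology of the fixed locus. Let $\rho$ run over the equivariant Chern roots of the normal bundle of $F$, and let $\rho_i$ be the coefficient of $\la_i$ in $\rho$. The {\em shift operator} $\sigma_i$ acts on the $F$-component by
\[ \sigma_if=q^{d_{F,i}}\prod_\rho\frac{\prod_{c\le0}(\rho+c\h)}{\prod_{c\le-\rho_i}(\rho+c\h)}\ f|_{\la_i\mapsto\la_i-\h}. \]
To define $d_{F,i}$, form the $W$-bundle over $\CC P^1$ associated with $\calo(-1)$ and the $i$-th factor of $T$. Then $d_{F,i}$ is the difference between the classes of the sections given by $F$ and by the fixed locus with positive normal weights. One has
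\[ \sigma_iS_\tau=S_\tau\,\hat\sigma_i(\tau), \]
where $\hat\sigma_i(\tau)$ is a homogeneous series, in $\tau$ and in effective Novikov monomials, of operators on the {\em non-localized} space $H[\h]$. The coordinates of $\tau$ in a $\QQ$-basis of $H$ are not shifted. Since $\hat\sigma_i$ commutes with $\h\p_a+a\,\circ$ for all $a\in H$, at $\h=0$ it is a quantum multiplication.

The operator $\hat\sigma_i$ is defined by push-forward along an evaluation map from moduli spaces of stable sections of the above bundle. The function $t_i$ maps this bundle to $\calo(-1)$, so all sections lie over $t_i=0$. Hence $\hat\sigma_i$ takes values in $H^{(i)}[\h]$, where $H^{(i)}\subset H$ is the kernel of restriction to $\{t_i\ne0\}$.

\medskip

{\bf 2. The master space.}
Fix $(Z,D)$ as in Theorem 0.4 and an integral ample class $\omega$ on $Z$. Until Section 7, $\La$ denotes the effective semigroup in $N_1(Z)$.

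Let $W$ be the fibre product over $Z$ of the blow-ups of $Z\times\CC$ along $D_i\times0$, $i=1,\dots,r$. It is non-singular because the $D_i$ are transverse, and it is projective over $\CC^r$. Denote by $B_i$ the $i$-th exceptional divisor and by $U_i=D_i-B_i$ the strict transform of $D_i\times\CC^r$. The divisor $B_i$ is a $\CC P^1$-bundle, and $U_i\cap B_i$ is a section of it.

A curve in $W$ which projects to $d\in\La$ and has degrees $c_i$ against the $U_i$ is given the Novikov monomial $Q^dy_1^{c_1}\cdots y_r^{c_r}$. Since $c_1(W)=c_1(Z)-\sum D_i+\sum U_i$, we have
\[ \deg y_i=1,\qquad\deg Q^d=\big(c_1(Z)-\textstyle\sum D_i\big)\cdot d . \]
For fixed $d$ the $c_i$ are bounded below, because $U_i$ plus a large multiple of $\omega$ is nef. For $d=0$ they are non-negative.

The fixed locus of $T$ is a disjoint union of copies $F_J$ of the strata $D_J$. The normal bundle of $F_J$ has one Chern root $\la_i-D_i$ for each $i\notin J$, and two Chern roots $\la_i$, $D_i-\la_i$ for each $i\in J$. The class $U_i$ restricts to $0$ in the first case and to $D_i-\la_i$ in the second.

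For $\g\in H^*(D_A)$, let $[\g]_A$ be the push-forward to $W$ of the pull-back of $\g$ to $\bigcap_{i\in A}U_i$. By the blow-up formula these classes give a decomposition $H=\bigoplus_AH^*(D_A)[\la]$. We put
\[ R=\QQ[\h,y_1^{\pm1},\dots,y_r^{\pm1}],\qquad\HH=H\otimes R . \]

The following operators act on $\bigoplus_JH^*(D_J)\otimes\QQ(\la,\h)[[y]][y^{-1}]$. Write $\delta_i=\sigma_i^{-1}\la_i$. On the $F_J$-component, with the index $i$ suppressed, (4) reads
\[ \begin{array}{lll}
i\notin J:&\sigma f=(\la-D)\,f(\la-\h),&\delta f=\dfrac{\la+\h}{\la-D+\h}\,f(\la+\h);\\[3mm]
i\in J:&\sigma f=\dfrac{y\la}{D-\la+\h}\,f(\la-\h),\quad&\delta f=\dfrac{D-\la}{y}\,f(\la+\h).
\end{array} \]
Thus $\sigma\delta=\la$ and $\delta\sigma=\la+\h$. Both operators commute with $\nabla_U=\h y\,\p/\p y+U$. Introduce
\[ x_i=\sigma_i+y_i,\quad\theta_i=\delta_i-1,\quad
\xi_i=\frac{x_i\theta_i-D_i}{\h},\quad\eta_i=\frac{\nabla_{U_i}-y_i\theta_i}{\h}. \]
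Operators with different indices commute. For equal indices,
\[ [\theta,x]=\h,\quad[\xi,x]=x,\quad[\xi,\theta]=-\theta,\quad[\eta,y]=y,\quad[\xi,y]=[\eta,x]=[\eta,\theta]=0, \]
\[ \la=x\theta+x-y\theta-y. \tag{2.1} \]
In particular, all the $\xi_i$ and $\eta_i$ commute with each other.

\medskip

{\bf 3. Curves in the fibres.}
Denote by $S^0$ the fundamental solution of $W$ at $\tau=0$, $Q=0$, and put $N=S^0\HH$. We compute this module.

Consider one index, and treat $D$ as a formal variable. Define
\[ g_{00}=\exp(y\theta/\h)\,1,\quad g_{10}=\theta g_{00}/D,\qquad
g_{01}=\exp(\sigma/\h)\,1,\quad g_{11}=\theta g_{01}. \]
The first two series use the operators for $i\notin J$, and the last two those for $i\in J$. Division by $D$ is possible because $\theta1=D/(\la-D+\h)$ in the first case. We have
\[ x\exp(y\theta/\h)=\exp(y\theta/\h)\,\sigma,\qquad\theta\exp(\sigma/\h)=\exp(\sigma/\h)\,\delta. \tag{3.1} \]
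In the first case $\sigma\theta1=D$ and $\nabla_U1=0$. In the second case $x\delta1=D$ and $\nabla_U1=y\delta1$. It follows that
\[ xg_{10}=g_{00},\qquad xg_{11}=Dg_{01},\qquad\eta g_{ab}=0 . \]

For $\g\in H^*(D_A)$ let $\Psi_A(\g)$ be the vector with $F_J$-components
\[ \g_J\prod_{i=1}^r g_{a_ib_i}(D_i,\la_i,y_i), \]
where $a$ and $b$ are the indicator functions of $A$ and $J$. Let $i\notin A$, $A'=A\cup\{i\}$, and let $\iota:D_{A'}\to D_A$ be the inclusion. Both $\iota_*\iota^*$ and $\iota^*\iota_*$ are multiplication by $D_i$. So the last identities give
\[ \theta_i\Psi_A(\phi)=\Psi_{A'}(\iota^*\phi),\qquad x_i\Psi_{A'}(\g)=\Psi_A(\iota_*\g). \tag{3.2} \]
Consequently $\xi_i$ acts by $0$ on $\Psi_A(\phi)$ and by $-1$ on $\Psi_{A'}(\g)$, while $\eta_i$ annihilates both. For $m\in\ZZ^r$ and $\g\in H^*(D_{\nu(m)})$ put
\[ \lan\g\ran_m=\prod_{m_i\ge0}x_i^{m_i}\prod_{m_i<0}\theta_i^{-m_i-1}\ \Psi_{\nu(m)}(\g), \]
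and extend this $R$-linearly in $\g$. We write $m^\pm=\max(\pm m,0)$.

\medskip

{\bf Proposition 3.1.} {\em (a) The maps $\g\mapsto\lan\g\ran_m$ identify $N$ with $\bigoplus_mH^*(D_{\nu(m)})\otimes R$. For $\g\in H^*(D_{\nu(m)})[\h]$, the operators $\xi_i$ and $\eta_i$ act on $y^c\lan\g\ran_m$ by $m_i$ and $c_i$, and $\deg\lan\g\ran_m=\deg\g+\sum m_i^+$.

(b) $\sigma_iN=S^0(H^{(i)}\otimes R)$.}

{\em Proof.} We first find the operator $U_i\circ$ at $\tau=0$, $Q=0$. Consider stable maps with monomial $y^c$, $c\neq0$. They lie in the fibres of the $(\CC P^1)^s$-bundle $\bigcap_{c_j>0}B_j$, which has codimension $s$ in $W$. The two-point evaluation map lands in the fibre square of this bundle, which has dimension $\dim W$. The virtual dimension is $\dim W-1+\sum c_j$. So only the lines contribute.

The lines are unobstructed. Hence $U_i\circ=U_i+y_i\,j_*\pi^*\pi_*j^*$, where $j$ is the inclusion of $B_i$ and $\pi$ is its ruling. In the notation of (3.2),
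\[ U_i\circ[\phi]_A=[\iota^*\phi]_{A'},\qquad
U_i\circ[\g]_{A'}=(D_i-\la_i-y_i)[\g]_{A'}+y_i[\iota_*\g]_A . \]
On the other hand, (2.1) and (3.2) give
\[ (\h+y_i\theta_i)\Psi_{A'}(\g)=(D_i-\la_i-y_i)\Psi_{A'}(\g)+\Psi_A(\iota_*\g). \tag{3.3} \]
On the vectors $\Psi$ we have $\nabla_{U_i}=y_i\theta_i$. Therefore the $\QQ[\la]$-linear map
\[ [\g]_A\mapsto\Big(\prod_{i\in A}y_i\Big)\Psi_A(\g) \]
satisfies the same equations $\nabla_{U_i}S=S(U_i\circ)$ as $S^0$. At $y=0$ it is the restriction to the fixed locus. These equations determine a power series in $y$ from its constant term, so the map equals $S^0$. Thus $N$ is the $R[\la]$-span of the $\Psi_A(\g)$.

From (2.1) and (3.2) we also get
\[ \begin{aligned}
\sigma_i\Psi_A(\phi)&=(\la_i-D_i)\Psi_A(\phi)+y_i\Psi_{A'}(\iota^*\phi),\\
\sigma_i\Psi_{A'}(\g)&=\Psi_A(\iota_*\g)-y_i\Psi_{A'}(\g).
\end{aligned} \tag{3.4} \]
The operators $\sigma_i,\delta_i$ commute with $\la_i$ up to a shift. So (3.2)--(3.4) show that they preserve $N$, and $N$ contains all the $\lan\g\ran_m$. Conversely, the $R$-span of the $\lan\g\ran_m$ is stable under $x_i,\theta_i$ by (3.2) and the relation $[\theta,x]=\h$. It is then stable under $\la_i$ by (2.1), and so equals $N$.

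The eigenvalues follow from the commutation relations, and they show that the sum over $m$ is direct. The operators $x_i$ on the components with $i\notin J$, and $\theta_i$ on those with $i\in J$, are injective by (3.1). Hence the $F_{\nu(m)}$-component of $\lan\g\ran_m$ determines $\g$. The degree formula holds since $\deg\Psi_A(\g)=\deg\g$, $\deg x_i=1$ and $\deg\theta_i=0$. This proves (a).

By (3.4), $(S^0)^{-1}\sigma_iN$ is spanned over $R[\la]$ by the classes $\la_i[\phi]_A$ and $[\iota_*\g]_A-[\g]_{A'}$. The equivariant cohomology of $\{t_i\ne0\}$ is $\bigoplus_{A\not\ni i}H^*(D_A)[\la]/(\la_i)$, and $[\g]_{A'}$ restricts there to $[\iota_*\g]_A$. So these classes generate the kernel of restriction. This proves (b). $\square$

\medskip

{\bf 4. The mirror transformation.}
We call $\tau\in H[y^{\pm1}][[\La]]$ {\em admissible} if it is homogeneous of degree $1$ and has no $Q^0$-term. For such $\tau$, the quantum product and the operators $\hat\sigma_i(\tau)$ preserve $\HH[[\La]]$. Indeed, the coefficient of each $Q^d$ is homogeneous, is polynomial in $\la,\h$, and has $y$-exponents bounded below. So it is a Laurent polynomial in $y$. Put
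\[ \calt_\tau=S_\tau\,\HH[[\La]] . \]
The {\em order} of $Q^d$ is $\omega\cdot d$. Since $S_\tau=S^0$ at $Q=0$, we have:
\[ \text{the coefficients of lowest order of any $f\in\calt_\tau$ belong to $N$.} \tag{4.1} \]

{\bf Proposition 4.1.} {\em For admissible $\tau$ we have $\calt_\tau\subset N[\h^{-1}][[\La]]$. The operators $\nabla_p,\sigma_i,\delta_i$ preserve $\calt_\tau$. On $\calt_\tau/\h\calt_\tau=H[y^{\pm1}][[\La]]$ each of them acts as quantum multiplication by some element.}

{\em Proof.} Write $S_\tau=S^0L$, $L=\sum L_dQ^d$. The operator $S^0$ commutes with $\omega$. So (1.1) with $p=\omega$ expresses $(\h\,\omega\cdot d+\operatorname{ad}\omega)L_d$ through the $L_{d'}$ of lower order and the coefficients of $(\omega+\p_\omega\tau)\circ$. Since $\omega$ is nilpotent, induction shows that $L_d$ preserves $\HH[\h^{-1}]$. This is the first claim.

The claims about $\nabla_p$ and $\sigma_i$ are facts (1) and (4). Further, $\hat\sigma_i(\tau)$ maps $\HH[[\La]]$ to $(H^{(i)}\otimes R)[[\La]]$. It is onto at $Q=0$ by Proposition 3.1(b), and therefore it is onto. As $\la_iH\subset H^{(i)}$, we get $\la_i\calt_\tau\subset\sigma_i\calt_\tau$. So $\delta_i$ preserves $\calt_\tau$.

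Modulo $\h$ we have $\sigma_i\delta_i=\delta_i\sigma_i=\la_i$. Thus $\sigma_i$ is injective modulo $\h$, and $\delta_i(a)=\delta_i(1)\circ a$, because $\sigma_i$ takes both sides to $\la_ia$. $\square$

\medskip

Put $\Xi_i=\xi_i-\p_{D_i}$. The commuting operators $\Xi_i,\eta_i$ act on $Q^dy^c\lan\g\ran_m$ by the integers $m_i-D_i\cdot d$ and $c_i$. By Proposition 4.1, the operators
\[ \h\Xi_i=x_i\theta_i-\nabla_{D_i},\qquad\h\eta_i=\nabla_{U_i}-y_i\theta_i \]
preserve every $\calt_\tau$. The mirror map will be chosen so that the factor $\h$ can be removed.

\medskip

{\bf Proposition 4.2.} {\em There exist an admissible $\tau$ and an $I$-function $\II=S_\tau u\in\calt_\tau$ of degree $0$ which is annihilated by all the $\Xi_i$ and $\eta_i$. For this $\tau$, the operators $\Xi_i$ and $\eta_i$ preserve $\calt_\tau$.}

{\em Proof.} Start with $\tau=0$, $u=1$. The $Q^0$-term of $f=S_\tau u$ is $\lan1\ran_0$, which is annihilated. Suppose that all terms of $f$ of order less than $n$ are annihilated, and let $Q^df_d$ be a term of order $n$. By Propositions 3.1 and 4.1 it is a finite sum of joint eigenvectors. Let $Q^df'_d$ be the sum of those whose joint eigenvalue is not zero.

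The series $\h\Xi_if$ and $\h\eta_if$ lie in $\calt_\tau$ and have no terms of order less than $n$. By (4.1), their coefficients at $Q^d$ lie in $N$. Now $N$ is the direct sum of its eigenspaces, and each summand of $Q^df'_d$ is multiplied by a non-zero integer under one of our operators. Hence $\h f'_d\in N$. Write
\[ \h f_d'=S^0(a+\h b),\qquad a\in H[y^{\pm1}],\quad b\in\HH, \]
and replace $\tau$ by $\tau-Q^da$ and $u$ by $u-Q^db$. This preserves homogeneity. By fact (1), it changes $f$ by $-Q^df'_d$ plus terms of higher order. Doing so for all $d$ of order $n$, and then for $n+1,n+2,\dots$, we obtain $\II$.

The operator $\h\Xi_i$ acts on $\calt_\tau/\h\calt_\tau$ as a quantum multiplication, and it annihilates the invertible element $u|_{\h=0}$. So it acts by zero, which means that $\Xi_i\calt_\tau\subset\calt_\tau$. The same argument applies to $\eta_i$. $\square$

\medskip

Fix this $\tau$. For $w\in\ZZ^r$, denote by $M_w$ the span of those homogeneous series $Q^bf$, with $b\in N_1(Z)$ and $f\in\calt_\tau$, which have the form
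\[ \sum_dQ^d\lan\g_d\ran_{w+Dd},\qquad\g_d\in H^*(D_{\nu(w+Dd)})[\h^{\pm1}]. \tag{4.2} \]
Thus $\II\in M_0$. The operators $\h$ and $\nabla_p$, for divisor classes $p$ on $Z$, preserve $M_w$. Multiplication by $Q^b$ changes $w$ to $w-Db$. The operator $x_i$ raises $w_i$ by $1$, and $\theta_i$ lowers it by $1$.

\medskip

{\bf Corollary 4.3.} {\em For $m\in\ZZ^r$ and $\g$ in a homogeneous basis of $H^*(D_{\nu(m)})$, there are homogeneous series $f_{m,\g}\in M_m\cap\calt_\tau$ with $Q^0$-term $\lan\g\ran_m$ and with $f_{m,\g}=x^{m^+}f_{-m^-,\g}$. Every homogeneous element of $M_w\cap Q^b\calt_\tau$ is a $Q$-adically convergent linear combination of series
\[ \h^aQ^df_{w+Dd,\g},\qquad a\ge0,\quad d\in b+\La, \tag{4.3} \]
of the same degree as itself.}

{\em Proof.} Up to any given order, an element of $\calt_\tau$ involves finitely many eigenvalues. Its projection to a joint eigenspace is then given by a polynomial in the $\Xi_i,\eta_i$. Since $\calt_\tau$ is $Q$-adically closed, it is stable under these projections. For $m\le0$ we project $S_\tau(S^0)^{-1}\lan\g\ran_m$, and for other $m$ we apply $x^{m^+}$. The expansion is obtained by subtracting lowest order terms repeatedly, using (4.1) and Proposition 3.1(a). $\square$

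\medskip

{\bf 5. Restriction to the strata.}
For a series $f$ of the form (4.2) put
\[ \Phi_Jf=\sum_dq^d\,\Phi_J(w+Dd,\g_d). \]
The map $\Phi_J$ commutes with $\h$ and $\nabla_p$, and it takes $Q^b$ to $q^b$. Formulas (3.2) and the eigenvalues of $\xi_i$ give
\[ \Phi_Jx_i=\Phi_J\quad(i\notin J),\qquad\Phi_J\theta_j=\Phi_J\quad(j\in J). \tag{5.1} \]
With the grading $\deg q^d=(c_1(Z)-\sum_{j\in J}D_j)\cdot d$ we have $\deg\Phi_Jf=\deg f-\sum_{i\notin J}w_i$. The next proposition contains Theorem 0.4.

\medskip

{\bf Proposition 5.1.} {\em The series $I_J=\Phi_J\II$ is an $I$-function of $D_J$. So is $I_J+\epsilon\,\Phi_Jf/\h$ for any $f\in M_w\cap\calt_\tau$, where $\epsilon^2=0$.}

{\em Proof.} By (3.1) and induction on $m\ge0$ and $n\ge1$,
\[ \begin{aligned}
x^mg_{00}&=\exp(y\theta/\h)\prod_{c=0}^{m-1}(\la-D-c\h),\\
\theta^{n-1}g_{10}&=\exp(y\theta/\h)\,\frac{\prod_{c=1}^{n-1}(D-c\h)}{\prod_{c=1}^{n}(\la-D+c\h)},\\
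x^mg_{01}&=\exp(\sigma/\h)\ y^m\prod_{c=1}^m\frac{D+c\h}{D-\la+c\h},\\
\theta^{n-1}g_{11}&=\exp(\sigma/\h)\ y^{-n}\prod_{c=0}^{n-1}(D-\la-c\h).
\end{aligned} \]
In each line the exponential is $1+O(y)$. Put $\mu_i=\la_i$ for $i\notin J$ and $\mu_i=-y_i/\la_i$ for $i\in J$. We conclude that the $F_J$-component of $\mu^{-m}\lan\g\ran_m$ is a power series in $y$, whose value at $y=0$ is $\Phi_J(m,\g)+O(1/\la)$.

By (1.3) and fact (3), the $F_J$-component of $\II+\epsilon f/\h$ satisfies the twisted form of (1.2). Rescale $\epsilon$ by $\mu^{-w}$, and substitute $q^d=Q^d\mu^{Dd}$. The component becomes a power series in $q,y$. Its value at $y=0$ is $I_J+\epsilon\,\Phi_Jf/\h+O(1/\la)$.

Now consider the twisted correlators. A curve of degree $d$ in $F_J$ has the monomial $Q^d\prod_{j\in J}y_j^{D_j\cdot d}$. By Riemann--Roch, the twisting class equals
\[ \prod_{i\notin J}\la_i^{D_i\cdot d-1}\ \prod_{j\in J}\la_j^{-1}(-\la_j)^{-D_j\cdot d-1}\ \big(1+O(1/\la)\big). \]
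The dual basis $\phi^\alpha$ of the twisted pairing carries the Euler class of the normal bundle as a factor. The product of these three factors is $q^d(1+O(1/\la))$.

So we may put $y=0$ in the twisted identity (1.2). After that, each coefficient in $q$ and $\h$ is polynomial in the $1/\la_i$, and we may put $1/\la=0$. The result is the untwisted identity (1.2) for $I_J+\epsilon\,\Phi_Jf/\h$. $\square$

\medskip

{\bf 6. The dimension count.}
Split the indices as $\{1,\dots,r\}=J\sqcup K$, and let $Y$ be a connected component of $D_J$. In this section we make two assumptions:

(i) $Y\cap D_i=\emptyset$ for all $i\in K$;

(ii) $c_1(Z)=P+\sum_{i\in K}a_iD_i$ numerically, where $P$ is an ample $\QQ$-divisor and $a_i\le1$.

The $a_i$ may be negative. Let $\Gamma\subset N_1(Z)$ be the lattice of classes with $D_i\cdot d=0$ for all $i\in K$. Denote the ranks of $\Gamma$ and $N_1(Z)$ by $\kappa$ and $\kappa+s$. We write $\Phi$ for the $Y$-component of $\Phi_J$.

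By (i), $\Phi(m,\g)=0$ as soon as $m_i<0$ for some $i\in K$. Therefore:
\[ \begin{gathered}\text{if $f\in M_w$ and $w_i\le0$ for all $i\in K$, then $\Phi f$ involves}\\
\text{only those $q^d$ with $D_i\cdot d\ge0$ for all $i\in K$.}\end{gathered} \tag{6.1} \]
On series with this property, let $\Pi$ be the operation of keeping the terms with $d\in\Gamma$. It is a ring homomorphism. It fixes the Novikov monomials of $Y$, because curves in $Y$ have degrees in $\Gamma$. So $\Pi$ takes $I$-functions of $Y$ to $I$-functions.

\medskip

{\bf Proposition 6.1.} {\em Let $f\in M_w\cap\calt_\tau$ be homogeneous, with $w_i=0$ for all $i\in K$, and put $g=\Pi\Phi f$. Then the iterated derivatives of $g$ under the operators $\nabla_p$ span a finite-dimensional space over the field generated by $\h$ and the $q^b$, $b\in\Gamma$.}

{\em Proof.} Fix a norm on $N_1(Z)$ and a basis of divisor classes. Let $v(n)$ be the dimension over $\QQ$ of the span of the series
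\[ \h^aq^b\,\nabla^cg,\qquad b\in\Gamma,\quad0\le a\le n,\quad|b|,|c|\le n. \tag{6.2} \]
We will prove that $v(n)=O(n^{\kappa+1})$. This suffices. Indeed, if $e$ of the derivatives are independent over the field, then $v(n)\ge e\,C_0n^{\kappa+1}$ for large $n$, where $C_0>0$ depends only on $\Gamma$ and the norm. So $e$ is bounded.

Choose a basis $g_1,\dots,g_{v(n)}$ among the series (6.2). Then $g_\alpha=\Pi\Phi f_\alpha$, where $f_\alpha=\h^aQ^b\nabla^cf$. Curves cut out by very ample divisors span $N_1(Z)_\QQ$ and meet each $D_i$ non-negatively. Choose $s$ of their classes $\beta_1,\dots,\beta_s$ which are independent modulo $\Gamma$. For $\beta=n_1\beta_1+\dots+n_s\beta_s$ with $0\le n_1,\dots,n_s\le n$, put
\[ F_{\alpha,\beta}=\prod_{j\in J}\theta_j^{e_j}\ \prod_{i\in K}x_i^{D_i\cdot\beta}\ Q^\beta f_\alpha . \]
Here we fix a large integer $C$, independent of $n$, and choose the $e_j\ge0$ so that all the $F_{\alpha,\beta}$ lie in the same space $M_{w'}$, with $w'_j=-Cn$ on $J$ and $w'_i=0$ on $K$. We also arrange that $D_i\cdot\beta\le Cn$. By (5.1),
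\[ \Phi F_{\alpha,\beta}=q^\beta\,\Phi f_\alpha . \]
Let $\Pi_n$ delete from a series all $q^d$ such that $D_i\cdot d>Cn$ for some $i\in K$. We estimate the dimension of the span of the series $\Pi_n\Phi F_{\alpha,\beta}$ in two ways.

{\em These $v(n)(n+1)^s$ series are linearly independent.} Take a non-trivial linear combination. The vectors $(D_i\cdot\beta)_{i\in K}$ are distinct for distinct $\beta$. Among the $\beta$ which occur, pick one whose vector is minimal for the coordinatewise order. By (6.1), the terms with $d\in\beta+\Gamma$ come from this $\beta$ alone. Their sum is $q^\beta$ times a non-trivial combination of the $g_\alpha$, so it is not zero.

{\em They lie in a space of dimension $O(n^{\kappa+s+1})$.} Each $F_{\alpha,\beta}$ has degree $O(n)$ and lies in $Q^b\calt_\tau$ with $|b|=O(n)$. Expand it in the series (4.3) for $w'$.

Suppose that $D_i\cdot d>Cn$ for some $i\in K$, and put $m=w'+Dd$. By (5.1), the factors $x_i$ with $i\in K$ can be dropped from $f_{m,\g}$ without changing $\Phi f_{m,\g}$. What is left satisfies the hypothesis of (6.1). Hence $\Pi_n\Phi$ annihilates $\h^aQ^df_{m,\g}$.

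For the remaining terms, $D_i\cdot d\le Cn$ for all $i\in K$. By Proposition 3.1(a), the degree of such a term is at least
\[ a+\Big(c_1(Z)-\sum_{i=1}^rD_i\Big)\cdot d+\sum_{i=1}^r(w_i'+D_i\cdot d)^+
\ \ge\ a+c_1(Z)\cdot d+\sum_{i\in K}(D_i\cdot d)^--|J|\,Cn . \]
By (ii), the right side equals
\[ a+P\cdot d+\sum_{i\in K}\big(a_i(D_i\cdot d)^++(1-a_i)(D_i\cdot d)^-\big)-|J|\,Cn
\ \ge\ a+P\cdot d-O(n). \]
So $a+P\cdot d\le O(n)$. Since $d\in b+\La$ and $P$ is ample, both $a$ and $|d|$ are $O(n)$. There are $O(n^{\kappa+s+1})$ such triples $(a,d,\g)$.

Comparing the two estimates gives $v(n)=O(n^{\kappa+1})$. $\square$

\medskip

{\bf Corollary 6.2.} {\em Under the assumptions (i) and (ii), the conclusion of Theorem 0.1 holds for $Y$, with series supported on $\La\cap\Gamma$.}

{\em Proof.} By Proposition 5.1, $\Pi\Phi\II$ is a homogeneous $I$-function $S_{\tau(q)}u$ of $Y$. This defines $\tau(q)$. Let $m_j=-1$ on $J$ and $m_i=0$ on $K$, and let $\g$ run over a homogeneous basis of $H^*(Y)\subset H^*(D_J)$. The series $\Pi\Phi f_{m,\g}$ has constant term $\g$ and degree $\deg\g$. By Proposition 5.1 and (1.3), it equals $S_{\tau(q)}G\g$ for some $G\g$ with coefficients in $H^*(Y)[\h]$. This defines $G$. The columns are holonomic by Proposition 6.1. $\square$

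\medskip

{\bf 7. Varieties of Fano type.}
We return to $X$, $\Delta$ and $Y$ of the Introduction. The divisor $\Delta$ may be rigid and badly singular along $Y$, so we cannot resolve it without changing $Y$. We add a dimension instead.

\medskip

{\bf Proposition 7.1.} {\em There is a pair $(Z,D)$ with a morphism $Z\to X$ such that $Y$ is a component of a stratum $D_J$ and the assumptions (i), (ii) hold. Moreover, $\Gamma\to N_1(X)$ is injective and preserves the grading.}

{\em Proof.} Choose an ample Cartier divisor $L$ on $X$ such that $\Delta+L/2$ is ample. Let $\pi:Z_0\to X$ be the projectivization of $\calo\oplus\calo(L)$. It has disjoint sections $X_0$ and $X_\infty\sim X_0+\pi^*L$, and
\[ -K_{Z_0}=X_0+X_\infty-\pi^*K_X . \]
We place $Y$ in $X_\infty$. It is then a component of the intersection of $X_\infty$ and the $\pi^{-1}V_a$, and these divisors are transverse along $Y$.

For a small rational $\varepsilon\in(0,1/2)$ put
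\[ B=(1-\varepsilon)(X_0+X_\infty)+\pi^*\Delta . \]
The pair $(Z_0,B)$ is klt, since locally it is the product of $(X,\Delta)$ with a klt pair on a curve. The class
\[ P_0=-(K_{Z_0}+B)=\varepsilon(X_0+X_\infty)-\pi^*(K_X+\Delta) \]
is ample. Also
\[ B\sim_\QQ2(1-\varepsilon)X_0+\pi^*\big(\Delta+(1-\varepsilon)L\big), \]
and $\Delta+(1-\varepsilon)L$ is ample. So for sufficiently divisible $n$ the base locus of $|nB|$ is contained in $X_0$. In particular it misses $Y$.

Let $\varphi:Z\to Z_0$ be a projective log resolution of the base ideal of $|nB|$ and of the divisor $X_0+X_\infty+\sum\pi^{-1}V_a$. We can choose it to be an isomorphism over a neighbourhood of $Y$ (see \cite[Theorem 10.45]{Ko}). Let the $D_j$, $j\in J$, be the strict transforms of $X_\infty$ and the $\pi^{-1}V_a$. Let the $D_i$, $i\in K$, be the strict transform of $X_0$ and all the exceptional divisors. Then (i) holds.

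Write $\varphi^*(nB)\sim M+F$, where $M$ is base point free and $F$ is the fixed part. The divisor $F$ is supported on the $D_i$ with $i\in K$, and $F\le\varphi^*(nB)$. By the klt property, all coefficients of $F/n-K_{Z/Z_0}$ are less than $1$. Since $Z_0$ is $\QQ$-factorial, there is an exceptional $\QQ$-divisor $E$, with arbitrarily small coefficients, such that $\varphi^*P_0-E$ is ample. Now
\[ c_1(Z)=\big(\varphi^*P_0-E+M/n\big)+\big(F/n-K_{Z/Z_0}+E\big) \]
is a decomposition as in (ii).

Divisor classes on $Z$ are spanned by pull-backs from $X$ and by the $D_i$, $i\in K$. So $\Gamma$ injects into $N_1(X)$. Modulo these $D_i$, the class $c_1(Z)-\sum_{j\in J}D_j$ is the pull-back of $-K_X-\sum V_a$. So the gradings agree. $\square$

\medskip

Theorem 0.1 follows from Proposition 7.1 and Corollary 6.2.

\medskip

{\em Proof of Corollary 0.2.} Here $\deg q^d\ge0$ for all effective $d$. By homogeneity, $G1$ is a scalar series $\exp f_0(q)$, and $\tau=h(q)+\sum f_i(q)p_i$. The string and divisor equations turn $\exp(f_0)\,S_\tau1$ into the stated substitution. $\square$

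\medskip

{\em Proof of Corollary 0.3.} Some non-zero operator $\sum_jc_j(q,\h)\nabla_i^j$ with coefficients in $\QQ[\La][\h]$ annihilates $I$. Dividing by a power of $\h$, we may assume that not all $c_j(q,0)$ vanish. Apply $S_\tau^{-1}$, use (1.1) and put $\h=0$. We get
\[ \Big(\sum_jc_j(q,0)\,(p_i+q_i\,\p\tau/\p q_i)^{\circ j}\Big)\circ\big(G(q,0)1\big)=0, \]
and the second factor is invertible. $\square$

\end{document}
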